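# Zamolodchikov periodicity and the modularity of Nahm sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** A folklore conjecture says that the Nahm sum with matrix $C_X\otimes C_Y^{-1}$ is modular for all Dynkin diagrams $X,Y$ of type ADET. We prove it whenever one diagram has type A, or exactly one is a tadpole. This covers eleven of the sixteen ordered pairs of types, in all ranks. The proof pairs the Nahm sum with descendant state integrals through a higher-rank Wronskian.

## 1. Introduction

Write $\mathbf e(x)=e^{2\pi ix}$ and $q^x=\mathbf e(x\tau)$. For a diagram $X$ of type ADET, let $I_X$ be its adjacency matrix, $C_X=2-I_X$ its Cartan matrix, and $h_X$ its Coxeter number. The tadpole $T_n$ is $A_n$ with a loop at one end, and $h_{T_n}=2n+1$. Put
$$r=\operatorname{rk}X\cdot\operatorname{rk}Y,\qquad A=C_X\otimes C_Y^{-1},\qquad \sigma=\frac{r\,h_X}{24(h_X+h_Y)},$$
$$F_{X,Y}(\tau)=q^{-\sigma}\sum_{n\in\mathbb N^r}\frac{q^{n^tAn/2}}{(q;q)_{n_1}\cdots(q;q)_{n_r}}.$$
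The conjecture is that $F_{X,Y}$ is always a modular function. It comes from conformal field theory and is a basic test of Nahm's conjecture.

**Previous results.** The known cases are surveyed in [SW, §2] and [WW, §1]. Apart from examples of small rank, they are:

- $(A_n,T_k)$, by Andrews, Gordon, Feigin–Stoyanovsky, Warnaar–Zudilin and Creutzig–Garner;
- $(T_1,T_n)$, by Stembridge, Bressoud–Ismail–Stanton and Warnaar;
- $(A_1,D_n)$ and $(A_1,E_8)$, by Warnaar and Warnaar–Pearce;
- $(T_1,D_n)$ and $(T_n,T_1)$, proved in 2026 in [WW] and [CTW].

Pairs without a tadpole and with one diagram of type A are also accessible through fermionic character formulas for affine Lie algebras (Lepowsky–Primc, Georgiev, Hatayama et al., Butorac–Kožić–Primc). I claim no novelty for these.

**Theorem.** *Suppose that at least one of $X,Y$ has type A or T, and that they are not both of type T. Then $F_{X,Y}$ is a modular function for a congruence subgroup of $\mathrm{SL}_2(\mathbb Z)$.*

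To my knowledge this is new for
$$(D_n,T_k),\quad (E_n,T_k),\quad (T_k,E_n)\quad(k\ge1),\qquad (T_k,D_n)\quad(k\ge2),$$
where $n\ge4$ in type D. These families include the matrices $C_{D_n}$ and $C_{E_n}^{\pm1}$. The theorem also covers every $(T_k,A_n)$, including the pair $(T_3,A_1)$ listed as open in [SW].

I do not prove the conjecture for two tadpoles, or when both diagrams have type D or E. The proof gives neither the level nor product formulas.

**Method.** An, Garoufalidis and Li [AGL], building on Garoufalidis–Kashaev, Garoufalidis–Zagier and [GW], use a Wronskian duality for a $q$-difference equation to turn descendant state integrals into the modular cocycle of its $q$-series solutions. We build such a Wronskian in arbitrary rank (§4). It expresses $F_{X,Y}(\gamma\tau)$ through finitely many fixed $q$-series, with state integrals as coefficients (§7). Periodicity of the Y-system forces these coefficients to satisfy differential equations that do not depend on $\gamma$ (§§5, 8). Modularity then follows from [CDT].

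Several other ideas are borrowed. Viewing Nahm sums as traces of mutation loops is due to Cecotti–Neitzke–Vafa and Kato–Terashima, and was developed by Mizuno. Operator forms of periodicity go back to Fock–Goncharov and Kashaev–Nakanishi. Lemma 1 adapts Muller's covering argument. Proposition 4 is an elementary form of the flatness of Chern characters for Getzler's connection. The kernel estimates follow the Gabor matrix method of Cordero–Gröchenig–Nicola–Rodino.

## 2. Quoted results

**(R1) Periodicity** [Ke], [IIKKN]. Let $X,X'$ be ADE diagrams. The square product quiver $X\square X'$ is bipartite. Mutating alternately at all vertices of each colour, $2(h_X+h_{X'})$ times in total, restores both the Y-seed and the seed with principal coefficients.

**(R2) Quantum seeds** [BZ, Theorems 5.1 and 6.1]. The upper bound of a quantum seed is invariant under mutation. A mutation sequence that restores the classical seed also restores the quantum seed.

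**(R3) Sink-recurrent quivers.** These form the smallest mutation-invariant class with the following two properties. It contains all quivers without arrows. It contains any quiver with a sink such that deleting the sink, and deleting the sink together with its neighbours, both give members of the class. The class is closed under disjoint unions.

The mutable quivers of braid varieties are sink-recurrent [GLS]; see also the proof of [CG+, Theorem 7.13]. These include the double Bott–Samelson quiver of the $(n+1)$-st power of a Coxeter word of ADE type $X$. That quiver is the triangle product of $X$ and $A_n$, which is mutation equivalent to $X\square A_n$. So $X\square A_n$ is sink-recurrent.

**(R4) Katz's theorem** [Ka, Theorem 13.0]. Suppose that an operator in $\mathbb C(s)[d/ds]$, spread out over a finitely generated ring, has zero $p$-curvature for almost all primes $p$. Then it has regular singularities and finite local monodromy.

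**(R5) Calegari–Dimitrov–Tang** [CDT, Theorem 7.2.1 with its footnote, and the main theorem].

- (a) Let $g\in\mathbb Z[[z]]$ satisfy a linear differential equation over $\mathbb C(z)$ whose local monodromy is finite at $0$ and trivial outside $\{0,1/16,\infty\}$. Then $g$ is algebraic.
- (b) A weakly holomorphic modular form for a finite-index subgroup, with integer Fourier coefficients, is modular for a congruence subgroup.

Call an algebra *regular* if it is left and right Noetherian of finite global dimension. In characteristic zero, regularity is preserved by Ore localization, by Ore extensions twisted by automorphisms, and by crossed products with finitely generated abelian groups [MR, Chapters 1, 2, 7].

## 3. A regular algebra with an automorphism of finite order

Let $K=\mathbb Q(s)$, where $s=q^{1/L}$ and $L$ is sufficiently divisible. Let $\Lambda$ be a lattice with a nondegenerate rational skew form. Its quantum torus $\mathcal T$ has $K$-basis $x^\lambda$, with
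$$x^\lambda x^\mu=q^{\langle\lambda,\mu\rangle/2}x^{\lambda+\mu}.$$
Put $\Psi(z)=(-q^{1/2}z;q)_\infty=\sum_{n\ge0}q^{n^2/2}z^n/(q;q)_n$. Conjugation by $\Psi(x^\epsilon)$ is the following automorphism of the skew field of $\mathcal T$:
$$\operatorname{Ad}\Psi(x^\epsilon)\,x^\lambda=x^\lambda\,\frac{\Psi(q^{\langle\epsilon,\lambda\rangle}x^\epsilon)}{\Psi(x^\epsilon)}.\tag{1}$$

A *seed* is a finite set $S\subset\Lambda$ such that $\lambda\mapsto(\langle\epsilon,\lambda\rangle)_{\epsilon\in S}$ maps $\Lambda$ onto $\mathbb Z^S$. Its quiver has exchange matrix $(\langle\epsilon,\epsilon'\rangle)$. With $[t]_+=\max(t,0)$, define
$$\mu_\epsilon S=\{-\epsilon\}\cup\{\epsilon'+[\langle\epsilon,\epsilon'\rangle]_+\epsilon:\epsilon'\neq\epsilon\},\qquad 
\mathcal A(S)=\mathcal T\cap\bigcap_{\epsilon\in S}\operatorname{Ad}\Psi(x^\epsilon)\,\mathcal T.$$

Choose vectors $\epsilon^*$ dual to $S$. The monomials $x^{\epsilon^*}$, together with frozen monomials from a basis of $S^\perp$, form a quantum seed in the sense of [BZ]. By (1), its mutation at $\epsilon$ is the image under $\operatorname{Ad}\Psi(x^\epsilon)$ of such a quantum seed for $\mu_\epsilon S$. So $\mathcal A(S)$ is the upper bound, and (R2) gives
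$$\operatorname{Ad}\Psi(x^\epsilon)\,\mathcal A(\mu_\epsilon S)=\mathcal A(S).\tag{2}$$

By (1), $x^\lambda\in\mathcal A(S)$ whenever $\langle\epsilon,\lambda\rangle\ge0$ for all $\epsilon\in S$. For such $\lambda$, put $S'=S\cap\lambda^\perp$. Multiplication on either side by a high power of $x^\lambda$ moves any element of $\mathcal A(S')$ into $\mathcal A(S)$. Hence $\mathcal A(S')$ is the Ore localization of $\mathcal A(S)$ at $x^\lambda$. In particular, $\mathcal T$ is an Ore localization of $\mathcal A(S)$.

**Lemma 1.** *If the quiver of $S$ is sink-recurrent and $B$ is a regular $K$-algebra, then $\mathcal A(S)\otimes B$ is regular.*

*Proof.* We induct on the definition in (R3), allowing extra isolated vertices throughout. Mutation steps are covered by (2).

Suppose first that there are no arrows. Put $\alpha_\epsilon=x^{\epsilon^*}$ and $\alpha'_\epsilon=\alpha_\epsilon^{-1}(1+q^{-1/2}x^\epsilon)$. Then $q\alpha_\epsilon\alpha'_\epsilon-\alpha'_\epsilon\alpha_\epsilon=q-1$, and generators with different indices commute up to scalars. They generate an iterated Ore extension of $K$, which we localize at the normal elements $x^\epsilon$. By (1), $\mathcal A(S)$ is a crossed product of this localization with $S^\perp/\mathbb ZS$. The same description holds after tensoring with $B$, which proves regularity.

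Now let $\epsilon$ be a sink and $\mathcal A=\mathcal A(S)$. Put $\alpha=x^{\epsilon^*}$ and $z=x^{\pm\epsilon}$, with the sign chosen so that $z\in\mathcal A$. Localizing at $\alpha$ deletes $\epsilon$, and localizing at $z$ deletes its neighbours. So $\mathcal A_\alpha\otimes B$ and $\mathcal A_z\otimes B$ are regular by induction, and $\mathcal A_\alpha\cap\mathcal A_z=\mathcal A$.

By (1), for each $m$ there is a polynomial $P_m$ with $P_m(0)=1$ and $\alpha^{-m}P_m(z)\in\mathcal A$. Hence $1\in\alpha^m\mathcal A+z^m\mathcal A$, and
$$0\to\mathcal A\to\mathcal A_\alpha\oplus\mathcal A_z\to\mathcal A_{\alpha z}\to0$$
is exact. Its terms are flat on both sides, so it stays exact after tensoring with any $\mathcal A\otimes B$-module. Therefore a chain of one-sided ideals stabilizes once its two localizations do. Also, the flat dimension of any module is bounded in terms of the global dimensions of the three localizations. ∎

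Assume the hypothesis of the Theorem from now on. Write $I_X,I_Y$ for $I_X\otimes1$ and $1\otimes I_Y$. Let $\Gamma$ have basis $S=\{e_i,e_i'\}_{i=1}^r$, and set
$$\langle e_i,e_j\rangle=\langle e'_i,e'_j\rangle=0,\qquad \langle e_i,e'_j\rangle=(I_Y-I_X)_{ij},$$
$$Me_i=e_i'+\sum_j(I_Y)_{ij}e_j,\qquad Me'_i=-e_i.$$

The map $M$ preserves the form. The eigenvalues of $I_Y$ have the form $2\cos(\pi m/h_Y)$ with $0<m<h_Y$. Hence $M^{2h_Y}=1$ and $\det(1-M)\neq0$.

Since at most one diagram has a loop, $I_Y=[I_Y-I_X]_+$. So $MS$ is the mutation of $S$ at all the $e_i$.

If there is no tadpole, the quiver of $S$ consists of two copies of $X\square Y$. Otherwise it is the square product with $T_n$ replaced by $A_{2n}$. In both cases it is sink-recurrent.

Put $E=\prod_i\Psi(x^{e_i})$ and $N=2h_Y(h_X+h_Y)$.

**Proposition 2.** *The data $(\Gamma,\langle\,,\rangle,M)$ extend to a nondegenerate lattice $\Lambda$ in which $S$ is a seed, such that:*

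- *the eigenvalues of $M$ are roots of unity other than $1$;*
- *$\phi=\operatorname{Ad}E\circ M$ satisfies $\phi^N=1$.*

*The algebra $\mathcal A=\mathcal A(S)$ is $\phi$-stable, and $\mathcal A^e=\mathcal A\otimes\mathcal A^{op}$ is regular.*

*Proof.* Take $\Lambda_0=\Gamma\oplus\Gamma^*$, with $\Gamma^*$ isotropic and paired naturally with $\Gamma$. Put $M_0=M\oplus(M^{-1})^t$ and $\phi_0=\operatorname{Ad}E\circ M_0$. Here $S$ defines the quantum seed with principal coefficients.

Since $M_0^N=1$, the map
$$\phi_0^N=\operatorname{Ad}\big(E\cdot M(E)\cdots M^{N-1}(E)\big)$$
is the composite of $N$ bipartite quantum mutations. By (R1) and (R2), it sends the monomials of a lattice basis to the initial cluster and frozen variables. So it is induced by an isometry $1+\nu$ of $\Lambda_0$.

Periodicity of the Y-seed gives $\nu\Gamma=0$. Conjugation by $E$ preserves the $\Lambda_0/\Gamma$-grading, so $\nu\Lambda_0\subset\Gamma$. Since $1+\nu$ is an isometry, $\nu\Lambda_0\subset\Gamma\cap\Gamma^\perp$. Moreover $1+\nu$ commutes with $\phi_0$ and $\operatorname{Ad}E$, hence with $M_0$.

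Set
$$\Lambda=\Lambda_0+\tfrac1N(\Gamma\cap\Gamma^\perp),\qquad M=M_0(1-\nu/N).$$
Then $M$ is an isometry of $\Lambda$ with the same eigenvalues as $M_0$, and $\phi^N=(1+\nu)(1-\nu)=1$. The last two assertions follow from (2) and from Lemma 1, applied first with $B=K$ and then with $B=\mathcal A^{op}$. ∎

Identify $\mathbb Z^r$ with $\bigoplus\mathbb Ze_i$, and put
$$R(\lambda,\mu)=\langle\lambda,(1-M)^{-1}\mu\rangle,\qquad Q(\lambda)=\tfrac12R(\lambda,\lambda),\qquad D=\Lambda/(1-M)\Lambda.$$
Using $(1-M)(e_i+e_i')=\sum_j(2-I_Y)_{ij}e_j$ for the last identity, we get
$$R(\lambda,M\mu)=R(\mu,\lambda)=R(\lambda,\mu)-\langle\lambda,\mu\rangle,\qquad R(e_i,e_j)=(A-1)_{ij}.\tag{3}$$

## 4. The Wronskian class

For a bimodule $\mathcal N$ over an algebra $B$, write $\mathcal N_\natural=\mathcal N/[B,\mathcal N]$. A *trace* on $\mathcal N$ is a linear map out of $\mathcal N_\natural$.

Suppose that $B$ has a finite resolution $P$ by finitely generated projective bimodules. Let $\mathcal N,\mathcal N'$ be bimodules that are flat on both sides, and let $\varepsilon\in\mathcal N\otimes_B\mathcal N'$ commute with $B$. Then $1\mapsto\varepsilon$ lifts to a chain map
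$$J:P\to\mathcal N\otimes_BP\otimes_B\mathcal N',$$
unique up to homotopy. On a free bimodule, $J_j$ is a matrix over $\mathcal N\otimes\mathcal N'$. The Hattori–Stallings trace
$$\beta=\sum_j(-1)^j\operatorname{tr}J_j\in\mathcal N_\natural\otimes\mathcal N'_\natural$$
does not depend on $P$ or $J$. It plays the role of the Wronskian pairing of [AGL].

Adjoin to $\mathcal T$ central variables $y_1,\dots,y_r$ and a symbol $\mathsf M$ with $\mathsf Mx^\lambda\mathsf M^{-1}=x^{M\lambda}$. Put $E_y=\prod_i\Psi(y_ix^{e_i})\in\mathcal T[[y]]$ and
$$\mathcal N=\sum_{k\in\mathbb Z^r}\mathcal T[y]\,E_{q^ky}\mathsf M,\qquad \mathcal N'=\sum_{k\in\mathbb Z^r}\mathsf M^{-1}E_{q^ky}^{-1}\,\mathcal T[y].$$
We have
$$E_y=(1+q^{1/2}y_ix^{e_i})E_{q^{e_i}y},\qquad x^\lambda E_y=E_{q^{\langle\lambda,e\rangle}y}\,x^\lambda.\tag{4}$$

So $\mathcal N$ and $\mathcal N'$ are bimodules, and on either side they are directed unions of free modules of rank one. By (4), the element $\varepsilon=E_y\mathsf M\otimes\mathsf M^{-1}E_y^{-1}$ is invariant under $y\mapsto q^ky$, and therefore commutes with $\mathcal T$.

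To resolve $\mathcal T$, induce the cellular chain complex of $\Lambda_{\mathbb R}$ along $\mathbb Z[\Lambda]\to\mathcal T^e$, $\lambda\mapsto x^\lambda\otimes x^{-\lambda}$. Working over $K[y]$, we obtain
$$\beta_y\in\mathcal N_\natural\otimes_{K[y]}\mathcal N'_\natural.$$
This class is invariant under $y\mapsto q^ky$, and its construction commutes with specializing $y$.

**The value at $y=0$.** Here $J$ is induced by the automorphism $M^{-1}$ of the torus $\Lambda_{\mathbb R}/\Lambda$, and $\beta_0$ is its Reidemeister trace [Hu]. This automorphism has one fixed point in each Nielsen class, of index $\operatorname{sign}\det(1-M^{-1})=1$. Hence
$$\beta_0=\sum_{\lambda\in D}x^{-\lambda}\mathsf M\otimes\mathsf M^{-1}x^\lambda.\tag{5}$$

**The value at $y=1$.** Let $\mathcal H,\mathcal H'$ be the specializations of $\mathcal N_\natural,\mathcal N'_\natural$ at $y=1$. Let $\mathfrak A=\mathcal A\rtimes\mathbb Z/N$, with generator $\mathsf U$ acting as $\phi$. Define traces $\pi:\mathfrak A\to\mathcal H$ and $\pi':\mathfrak A\to\mathcal H'$ by
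$$\pi(a\mathsf U)=[aE\mathsf M],\qquad \pi'(\mathsf U^{-1}a)=[\mathsf M^{-1}E^{-1}a],$$
and by zero on the other graded pieces. We claim that there are idempotent matrices $p_\pm$ over $\mathfrak A\otimes_K\mathfrak A^{op}$ with
$$\beta_1=N\,(\pi\otimes\pi')(\operatorname{tr}p_+-\operatorname{tr}p_-).\tag{6}$$

To see this, put $\mathsf g=\mathsf U\otimes\mathsf U^{-1}$. The algebra $\Xi=\mathcal A^e\rtimes\langle\mathsf g\rangle$ is regular, so $\mathcal A$ has a finite resolution $P$ by finitely generated projective $\Xi$-modules. The map $J(z)=\mathsf g\otimes\mathsf g^{-1}z$ lifts $\mathsf U\otimes\mathsf U^{-1}$.

On a module $\Xi^mp$, compute with the basis $1,\mathsf g,\dots,\mathsf g^{N-1}$ of $\Xi$ over $\mathcal A^e$. The trace of $J$ is then $N$ times the $\mathsf g$-component of $\operatorname{tr}p$. Finally, $\mathcal T\otimes_{\mathcal A}P\otimes_{\mathcal A}\mathcal T$ resolves $\mathcal T$, and $J$ induces a lift of $\varepsilon$ on it. This proves (6).

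## 5. Flat traces

Let $\mathcal O\subset K$ be the localization of $\mathbb Z[1/m][s]$ at the polynomials whose coefficients generate the unit ideal. We enlarge $m$ finitely many times below. The ring $\mathcal O$ is stable under $\partial^k/k!$, where $\partial=d/ds$.

**Lemma 3.** *For suitable $m$, the classes $[x^\lambda E\mathsf M]$ generate a finitely generated $\mathcal O$-module $\mathcal H_{\mathcal O}$, which spans $\mathcal H$. The same holds for the classes $[\mathsf M^{-1}E^{-1}x^\lambda]$ in $\mathcal H'$.*

*Proof.* We treat $\mathcal H$; the other case is identical. Spanning follows from (4), since $\lambda\mapsto\langle\lambda,e\rangle$ maps onto $\mathbb Z^r$.

For $n\in\mathcal N|_{y=1}$, put $g_n(\lambda)=[x^\lambda n]$. Then
$$g_{x^\mu nx^{-\mu}}(\lambda)=q^{\langle\lambda,\mu\rangle}g_n(\lambda),\qquad g_{x^\mu n}(\lambda)=q^{\langle\lambda,\mu\rangle/2}g_n(\lambda+\mu).$$
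By (4), the elements $x^\mu E\mathsf Mx^{\mu'}$ with $|\mu|,|\mu'|\le k$ span a space of dimension $O(k^{\operatorname{rk}\Lambda})$. Put $g=g_{E\mathsf M}$. Since the form is nondegenerate, the same bound holds for the span of the functions $s^{\ell(\lambda)}g(\lambda+\mu)$ with $\ell\in\Lambda^*$ and $|\ell|,|\mu|\le k$. That is, $g$ is $s$-holonomic.

We show by induction on the rank that the values of any $s$-holonomic function generate a finitely generated $\mathcal O$-module. Let $\mu$ be a basis vector. A dimension count gives a recurrence
$$\sum_{j=0}^{l}P_j(s^\lambda,s)\,g(\lambda+j\mu)=0$$
with integer polynomials $P_j$ and $P_0P_l\ne0$.

Off finitely many affine hyperplanes, distinct monomials of $P_0P_l$ evaluate to distinct powers of $s$. There $P_0$ and $P_l$ evaluate to units of $\mathcal O$. So every value of $g$ is an $\mathcal O$-combination of values on finitely many hyperplanes. Restrictions to hyperplanes are holonomic [GL, Theorem 5.2], which completes the induction. ∎

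Let $\mathcal F$ be a commutative differential algebra over $\mathbb C(s)$. Call a $K$-linear map $Z:\mathcal H'\to\mathcal F$ **flat** if $Z\pi'=\operatorname{Tr}\circ\rho$, where:

- $\rho:\mathfrak A\to\mathcal B$ is a homomorphism of $K$-algebras;
- $\mathcal B$ has a derivation extending $\partial$;
- $\operatorname{Tr}:\mathcal B\to\mathcal F$ is a $K$-linear trace commuting with the derivations.

**Proposition 4.** *Let $v:\mathcal H\to K$ be linear. There is a nonzero operator $\mathcal L\in\mathbb C(s)[\partial]$, with regular singularities and finite local monodromy, that annihilates $g_Z=(v\otimes Z)(\beta_1)$ for every flat $Z$.*

*Proof.* Let $\mathcal A_{\mathcal O}$ consist of the $a\in\mathcal A$ such that every $\phi^j(a)$ has coefficients in $\mathcal O$. Put $\mathfrak A_{\mathcal O}=\mathcal A_{\mathcal O}\rtimes\mathbb Z/N$. Enlarge $m$ so that $v(\mathcal H_{\mathcal O})\subset\mathcal O$, and so that $p=p_\pm$ lifts to a matrix $\tilde p$ over $\mathfrak A_{\mathcal O}\otimes_{\mathbb Z}\mathfrak A_{\mathcal O}^{op}$.

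Fix $k$. Let $\mathfrak A^h$ be the base change of $\mathfrak A$ along $K\to K[h]/(h^{k+1})$, $s\mapsto s+h$. Regard it as a $K$-algebra through the standard inclusion $K\subset K[h]/(h^{k+1})$.

The image of $\tilde p$ over $\mathfrak A^h\otimes_K\mathfrak A^{op}$ is idempotent modulo $h$. Iterating $z\mapsto3z^2-2z^3$ turns it into an idempotent $\hat p$. This polynomial has integer coefficients, so
$$(v\pi\otimes\pi')(\operatorname{tr}\hat p)\in\mathcal H'_{\mathcal O}[h]/(h^{k+1}).$$

Let $Z$ be flat. The Taylor map $e^{h\partial}\rho$ is a ring homomorphism sending $s$ to $s+h$. So $(1\otimes e^{h\partial}\rho)(p)$ and $(1\otimes\rho)(\hat p)$ are both idempotent matrices over $\mathfrak A^h\otimes_K\mathcal B^{op}$. They agree modulo $h$, hence are conjugate. Apply $v\pi\otimes\operatorname{Tr}$ to their traces, compare coefficients of $h^k$, and use (6). We obtain
$$\frac{\partial^kg_Z}{k!}=Z(n_k),\qquad n_k\in\mathcal H'_{\mathcal O}\ \text{ independent of }Z.\tag{7}$$

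Let $U$ be the quotient of $\mathcal H'\otimes\mathbb C(s)$ by the common kernel of all flat $Z$. It is finite-dimensional. An operator $\sum c_k\partial^k/k!$ kills every $g_Z$ exactly when $\sum c_kn_k=0$ in $U$. These operators therefore form a nonzero left ideal. Let $\mathcal L$ be its monic generator, of order $l$.

The coefficients of $\partial^k/k!$ modulo $\mathcal L$, in the basis $\partial^j/j!$ for $j<l$, are the coordinates of $n_k\in U$ with respect to $n_0,\dots,n_{l-1}$. By Lemma 3, they all lie in one finitely generated $\mathcal O$-submodule of $\mathbb C(s)$. Consequently, for almost all primes $\ell$, the remainder of $\partial^\ell$ modulo $\mathcal L$ vanishes in characteristic $\ell$. This is the vanishing of the $\ell$-curvature, and (R4) applies. ∎

## 6. State integrals

Fix $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma(2)$ with $c>0$. Write
$$\tau=-\frac dc+\delta^2,\qquad \gamma\tau=\frac ac-\frac1{(c\delta)^2},\qquad |\arg\delta|<\frac\pi4.$$
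Put $\tilde q^x=\mathbf e(x\,\gamma\tau)$, and let $\tilde\Psi$ be $\Psi$ with $\tilde q$ in place of $q$.

### The integrand

For $\omega^c=1$ and $\operatorname{Im}\tau>0$, put
$$G_\omega(t)=\frac{\tilde\Psi(\omega^ae^{2\pi t/(c\delta)})}{\Psi(\omega e^{2\pi\delta t})}.$$
This is a form of the modular quantum dilogarithm of Garoufalidis–Kashaev–Zagier.

Define a permutation $n\mapsto m$ of $\{0,\dots,c-1\}$ by $\mathbf e(-\frac{m+1/2}{c})=-\omega\,\mathbf e(-\frac{d(n+1/2)}c)$. Splitting both infinite products into residue classes modulo $c$ gives, with $\mathsf b=\sqrt c\,\delta$,
$$G_\omega(t)=\prod_{n=0}^{c-1}\Phi_{\mathsf b}\Big(\frac t{\sqrt c}+i\mathsf b\big(\tfrac{n+1/2}c-\tfrac12\big)-\frac i{\mathsf b}\big(\tfrac{m+1/2}c-\tfrac12\big)\Big)^{-1}.$$
Here $\Phi_{\mathsf b}$ is Faddeev's function, normalized as in [AGL, §3.1]. Its standard properties [AK, Appendix A] show that:

- $G_\omega$ continues meromorphically to all our $\delta$;
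- its poles satisfy $\operatorname{Im}t<-\operatorname{Re}(1/\delta)/(2c)$;
- $G_\omega(t)\to1$ as $\operatorname{Re}t\to-\infty$, locally uniformly in $\delta$ and $\operatorname{Im}t$.

The triple product identity and the transformation laws of $\theta$ and $\eta$ give
$$G_\omega(t)\,G_{1/\omega}(-t)=\epsilon_\omega\,(\tilde q/q)^{1/24}\,\mathbf e(-t^2/2),\tag{8}$$
where $\epsilon_\omega$ is a root of unity independent of $\delta$. So on any closed horizontal strip without poles,
$$|G_\omega(t)|\le C\exp\big(2\pi\operatorname{Im}t\,[\operatorname{Re}t]_+\big).\tag{9}$$

### The finite part

For $(j,k)\in\{(a,b),(c,d)\}$ and $\mu\in\Gamma$, define an operator on functions on $D$ by
$$(H_{j,k}(\mu)\chi)(\lambda)=\chi(\lambda+j\mu)\,\mathbf e\big(jkQ(\mu)+kR(\mu,\lambda)\big).$$
Since $jk$ is even, (3) shows that $H_{j,k}$ is a representation of $\Gamma$.

**Lemma 5.** *There are functions $\chi,\chi':D\to\mathbb C$ such that, for all $\mu\in\Gamma$,*
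$$H_{c,d}(\mu)\chi'=\chi',\qquad \sum_{\lambda\in D}\chi(-\lambda)\,(H_{a,b}(\mu)\chi')(\lambda)=1.$$

*Proof.* On $\Gamma$, the form $R$ is symmetric modulo $\mathbb Z$. Let $D_0$ be the finite quotient of $\Gamma$ by its radical. Functions on $D_0$ can be viewed as functions on $D$ supported on the image of $\Gamma$. Both representations preserve this space and factor through $D_0$ on it.

The trace of $H_{a,b}(\mu)H_{c,d}(\mu')$ on this space vanishes unless $a\mu+c\mu'=b\mu+d\mu'=0$ in $D_0$, that is, unless $\mu=\mu'=0$. So the product of the two averaging projectors has trace $1/|D_0|\neq0$.

Choose an $H_{c,d}$-invariant $\chi'$ with nonzero $H_{a,b}$-average. Then choose an $H_{a,b}$-invariant functional taking the value $1$ on $\chi'$, and represent it by $\chi$. ∎

Let $\mathcal W$ be the finite-dimensional complex algebra generated by $u^\lambda$ ($\lambda\in\Lambda$) and $\mathsf m$, with relations
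$$u^\lambda u^\mu=\mathbf e\big(-\tfrac d{2c}\langle\lambda,\mu\rangle\big)u^{\lambda+\mu},\qquad \mathsf mu^\lambda\mathsf m^{-1}=u^{M\lambda},$$
together with $u^\lambda=1$ for $\lambda\in c\Gamma+c'\Lambda$ and $\mathsf m^{c''}=1$. Here $c'$ and then $c''$ are chosen sufficiently divisible. Define
$$t_{\mathcal W}(u^\lambda\mathsf m^{-1})=\chi'(\lambda)\,\mathbf e(dQ(\lambda)/c),$$
and let $t_{\mathcal W}$ vanish on the terms with other powers of $\mathsf m$. It is well defined because $\chi'$ is $H_{c,d}$-invariant, and it is a trace by (3).

### Operators and their traces

Take the Schrödinger representation $V(\xi)=\mathbf e(-\hat\xi)$ of $\Lambda_{\mathbb R}$ on $L^2(\mathbb R^{2r})$, with
$$V(\xi)V(\eta)=\mathbf e(-\tfrac12\langle\xi,\eta\rangle)V(\xi+\eta),$$
in which $\hat e_1,\dots,\hat e_r$ are the first $r$ coordinates. Then $V(-\xi)\hat e_iV(\xi)=\hat e_i+\langle e_i,\xi\rangle$. Let $\mathbf M_\infty$ be a metaplectic operator implementing $M$.

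Let $\psi$ be the standard Gaussian and $\psi_\xi=V(\xi)\psi$. We identify an operator $T$ with coefficients in $\mathcal W$ with its kernel $T(\eta,\xi)=(T\psi_\xi,\psi_\eta)$. Kernels compose by integration. Define
$$\operatorname{Tr}T=C_0\int t_{\mathcal W}(T(\xi,\xi))\,d\xi,\qquad C_0^{-1}=\int\mathbf M_\infty^{-1}(\xi,\xi)\,d\xi.$$
The second integral is a convergent Gaussian integral, hence nonzero.

For a Lipschitz map $\Theta$, say that $T$ has *type* $(\Theta,\epsilon,\kappa)$ if
$$\|T(\eta,\xi)\|\le C\exp\big(\epsilon|\xi|-\kappa|\eta-\Theta\xi|\big).$$
Suppose that $T,T'$ have types $(\Theta,\epsilon,\kappa)$ and $(\Theta',\epsilon,\kappa)$, with $\kappa\gg\epsilon$. The triangle inequality and Fubini's theorem give two facts.

- The product $TT'$ has type $(\Theta\Theta',C\epsilon,\kappa/C)$, where $C$ depends only on the Lipschitz constants.
- If $|\Theta\Theta'\xi-\xi|$ is bounded below by a positive multiple of $|\xi|$ at infinity, then $\operatorname{Tr}TT'$ converges and equals $\operatorname{Tr}T'T$.

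For $\zeta\in\Lambda_{\mathbb C}$ and every $\kappa$, the operator $V(\zeta)$ has type $(\mathrm{id},C|\operatorname{Im}\zeta|,\kappa)$, and $\mathbf M_\infty^{-1}$ has type $(M^{-1},0,\kappa)$.

Put
$$\mathbf M=\mathsf m\mathbf M_\infty,\qquad \mathbf x^\lambda=u^\lambda V(i\delta\lambda),\qquad \tilde{\mathbf x}^\mu=u^{a\mu}V\big(i\mu/(c\delta)\big)\quad(\mu\in\mathbb Z^r).$$
The $\mathbf x^\lambda$ satisfy the relations of $\mathcal T$ and commute with the $\tilde{\mathbf x}^\mu$.

Conjugating $\mathbf M_\infty^{-1}$ by $V((1-M^{-1})^{-1}\zeta)$ shows that $C_0\int(V(\zeta)\mathbf M_\infty^{-1})(\xi,\xi)\,d\xi=\mathbf e(Q(\zeta))$. Together with (3) and $ad-bc=1$, this gives
$$\operatorname{Tr}(\mathbf M^{-1}\mathbf x^\lambda\tilde{\mathbf x}^\mu)=q^{-Q(\lambda)}\,\tilde q^{\,Q(\mu)}\,(H_{a,b}(\mu)\chi')(\lambda).\tag{10}$$

For $w\in\mathbb C^r$ and an $r$-tuple $\omega$ of $c$-th roots of unity, put
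$$\mathbf G(w,\omega)=\prod_iG_{\omega_iu^{e_i}}(\hat e_i+w_i),\qquad y_i=\omega_ie^{2\pi\delta w_i},\qquad \tilde y_i=\omega_i^ae^{2\pi w_i/(c\delta)}.$$
This makes sense because the $u^{e_i}$ commute and have order dividing $c$. Also put
$$n_w(\xi)=\sum_i[\langle e_i,\xi\rangle+\operatorname{Re}w_i]_+\,e_i,\qquad \Theta_w(\xi)=M^{-1}(\xi+n_w(\xi)).$$

**Lemma 6.**

*(a) For every $\kappa$, all sufficiently small $\delta$, and $|\operatorname{Im}w|\le1$,*
$$\|\mathbf G(w,\omega)(\eta,\xi)\|\le C\exp\big(2\pi|\operatorname{Im}w|\,|n_w(\xi)|-\kappa|\eta-\xi-n_w(\xi)|\big).$$
*The constant $C$ is independent of $w$ and locally uniform in $\delta$.*

*(b) There is $c_0>0$ such that $|\Theta_w\xi-\xi|\ge c_0|\xi|$ whenever all $\operatorname{Re}w_i\le0$. For general $w$, the lower bound $c_0|\xi|-C|w|$ holds.*

*Proof.* (a) Diagonalize the $u^{e_i}$. The kernel is then a product of Gaussian factors and of integrals
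$$\int G(t+w_i)\,e^{-\pi(t-\langle e_i,\xi\rangle)^2-\pi(t-\langle e_i,\eta\rangle)^2}\,\mathbf e(pt)\,dt,$$
where $p$ is the $e_i$-coordinate of $\eta-\xi$. For small $\delta$ we can shift the contour by $\pm i\kappa'$, for any prescribed $\kappa'$, without meeting a pole. Apply (9) and take the better of the two signs.

(b) If all $\operatorname{Re}w_i\le0$, then $n=n_w(\xi)$ has coordinates $n_i=\theta_i\langle e_i,\xi\rangle$ with $\theta\in[0,1]^r$. By compactness, it suffices to show that for each $\theta$ the linear map $\xi\mapsto M^{-1}(\xi+n)$ has no nonzero fixed vector.

A fixed vector satisfies $\xi=-(1-M)^{-1}n$, so $\langle e,\xi\rangle=(1-A)n$ by (3). The inequality $n\cdot n\le n\cdot\langle e,\xi\rangle$ then gives $n^tAn\le0$. Since $A$ is positive definite, $n=0$ and $\xi=0$. The general bound follows from $|n_w-n_0|\le C|w|$. ∎

Define two shifts of the $i$-th coordinates of $(w,\omega)$:
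$$T_i:(w_i,\omega_i)\mapsto\big(w_i+i\delta,\ \omega_i\mathbf e(-d/c)\big),\qquad \tilde T_i:(w_i,\omega_i)\mapsto\big(w_i+i/(c\delta),\ \omega_i\mathbf e(-1/c)\big).$$
The shift $T_i$ multiplies $y_i$ by $q$ and fixes $\tilde y$. The shift $\tilde T_i$ fixes $y$ and multiplies $\tilde y_i$ by $\tilde q^{-1}$.

For $|\operatorname{Im}w|<1/2$, set
$$\rho_{w,\omega}(\mathsf M^{-1}E_{q^ky}^{-1}x^\lambda)=\mathbf M^{-1}\mathbf G(T^k(w,\omega))\,\mathbf x^\lambda,\qquad Z_{w,\omega}=\operatorname{Tr}\circ\rho_{w,\omega}.$$
These are our descendant state integrals. Each is defined once $\delta$ is small in terms of $k$ and $\lambda$.

The operators satisfy the relations (4): the first by the definition of $G$, and the second by a small contour shift. So $\rho_{w,\omega}$ is a bimodule map and $Z_{w,\omega}$ is a trace on $\mathcal N'$, in the sense that any finite set of the required identities holds for small $\delta$.

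By Lemma 6, each integral is holomorphic in $(w,\delta)$ and is $O(e^{C|w|})$. By dominated convergence, its limit as all $\operatorname{Re}w_i\to-\infty$ is obtained by replacing $\mathbf G$ with $1$.

## 7. The transformation formula

By (3), the formula $t_\chi(x^\lambda\mathsf M)=\chi(\lambda)q^{Q(\lambda)}$ defines a trace on $\mathcal T\mathsf M$. Applied termwise, it gives a trace $f_y$ on $\mathcal N$, with
$$f_y(x^\lambda E_y\mathsf M)=q^{Q(\lambda)}\sum_{n\in\mathbb N^r}\chi(\lambda+n)\,\frac{q^{n^tAn/2+R(\lambda,n)}\,y^n}{\prod_i(q;q)_{n_i}}.\tag{11}$$
For $|q|<1$, these series are entire in $y$ and are $O(e^{C|w|^2})$.

**Proposition 7.** *For small $\delta$ with $0<\arg\delta<\pi/4$,*
$$(f_y\otimes Z_{w,\omega})(\beta_y)=\sum_{n\in\mathbb N^r}\frac{\tilde q^{\,n^tAn/2}\,\tilde y^n}{\prod_i(\tilde q;\tilde q)_{n_i}}.$$

*Proof.* Represent $\beta_y$ by a finite sum $\sum_jn_j\otimes n'_j$, with each $n'_j$ of the form $\mathsf M^{-1}E_{q^ky}^{-1}x^\lambda$. Its invariance under $y_i\mapsto qy_i$ uses finitely many bimodule and commutator relations. Fix $\delta$ small enough for all of these.

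*Step 1: inserting $\tilde{\mathbf x}^\mu$.* Let $\varphi$ be an entire function on $\mathbb C^r$ that decays faster than any exponential in every horizontal tube. Then
$$\mathbf G[\varphi]=\int_{\mathbb R^r}\varphi(w)\mathbf G(w,\omega)\,dw$$
is multiplication by an entire function that is bounded in tubes. So it has type $(\mathrm{id},0,\kappa)$ for every $\kappa$. Hence for all $\mu\in\mathbb Z^r$ we can define
$$Z^\mu[\varphi](n')=\operatorname{Tr}\Big(\int\varphi(w)\rho_{w,\omega}(n')\,dw\cdot\tilde{\mathbf x}^\mu\Big).$$
This kills commutators, because $\tilde{\mathbf x}^\mu$ commutes with the $\mathbf x^\lambda$.

Conjugate under the trace by $V(\zeta)$, where $(1-M)\zeta=-i\mu/(c\delta)$. Up to a scalar, this removes the factor $V(i\mu/(c\delta))$ and replaces $\varphi(w)$ by $\varphi(w-w_\mu)$, where $w_\mu=\langle e,M\zeta\rangle$. Therefore
$$Z^\mu[\varphi](n'_j)=\int_{\mathbb R^r-w_\mu}\varphi(w)\,Z^\mu_{w,\omega}(n'_j)\,dw,\tag{12}$$
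where $Z^\mu_{w,\omega}(n'_j)$ is a constant multiple of $\operatorname{Tr}(\rho_{w+w_\mu,\omega}(n'_j)\,u^{a\mu})$.

This function is holomorphic of exponential growth for $|\operatorname{Im}(w+w_\mu)|<1/2$, with no further restriction on $\delta$. It is determined by the integrals (12). So it inherits $K[y]$-linearity, the trace relations, and covariance under the $T_i$. Its limit as $\operatorname{Re}w\to-\infty$ is $\operatorname{Tr}(\mathbf M^{-1}\mathbf x^\lambda\tilde{\mathbf x}^\mu)$, as one sees by replacing $\mathbf G$ with $1$ and undoing the conjugation.

*Step 2: periodicity.* Put
$$W_\mu(w,\omega)=\sum_jf_y(n_j)\,Z^\mu_{w,\omega}(n'_j).$$
The invariance of $\beta_y$ makes $W_\mu$ invariant under every $T_i$. These shifts are small compared with the width of the tube. So $W_\mu$ extends to an entire function of size $O(e^{C|w|^2})$.

The fibres of $(w,\omega)\mapsto\tilde y$ are exactly the orbits of the $T_i$. Hence
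$$W_\mu=\sum_{n\in\mathbb Z^r}c_{\mu,n}\,\tilde y^n.$$

*Step 3: the $\tilde q$-difference equation.* By the definition of $G$,
$$\mathbf G(\tilde T_i(w,\omega))=\mathbf G(w,\omega)\,(1+\tilde q^{-1/2}\tilde y_i\tilde{\mathbf x}^{e_i}).$$
Integrate this against $\varphi$. Since $G$ has no poles in the upper half-plane, the shift can be moved onto $\varphi$.

Take $\varphi=f_y(n_j)\,e^{-l\sum_k(w_k-w^0_k)^2}$, with $w^0$ real and $l$ large, and recall that $\tilde T_i$ fixes $y$. Apply (12) and sum over $j$. Step 2 allows us to move all contours back to $\mathbb R^r$. Letting $l\to\infty$ gives
$$W_\mu\circ\tilde T_i-W_\mu=\tilde q^{-1/2}\tilde y_i\,W_{\mu+e_i}.$$
Equivalently,
$$(\tilde q^{-n_i}-1)\,c_{\mu,n}=\tilde q^{-1/2}\,c_{\mu+e_i,\,n-e_i}.$$
Starting from $n_i=0$ and descending, we see that $c_{\mu,n}=0$ whenever some $n_i<0$. For $n\in\mathbb N^r$, iteration gives
$$c_{0,n}=c_{n,0}\,\frac{\tilde q^{\,n\cdot n/2}}{\prod_i(\tilde q;\tilde q)_{n_i}}.$$

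*Step 4: constant terms.* Let $\operatorname{Re}w\to-\infty$, so that $y$ and $\tilde y$ tend to $0$. By (5), (10) and Lemma 5,
$$c_{\mu,0}=\sum_{\lambda\in D}\chi(-\lambda)q^{Q(\lambda)}\operatorname{Tr}(\mathbf M^{-1}\mathbf x^\lambda\tilde{\mathbf x}^\mu)=\tilde q^{\,Q(\mu)}.$$
Since $Q(n)+n\cdot n/2=n^tAn/2$, the formula follows. ∎

## 8. The state integral is flat

**Proposition 8.** *The map $Z_\gamma=(q/\tilde q)^\sigma Z_{0,1}$ is flat, as a map from $\mathcal H'$ to germs at $\delta=0$ of holomorphic functions on the sector.*

*Proof.* Write $\Theta=\Theta_0$. At $s=1$, formula (1) gives
$$\phi(x^\lambda)=x^{M\lambda}\prod_i(1+x^{e_i})^{-\langle e_i,M\lambda\rangle}.$$
Substitute $x^\lambda=e^{t\langle\lambda,\xi\rangle}$ and let $t\to\infty$. The resulting maps of $\Lambda_{\mathbb R}$ tend uniformly to $\Theta$. Hence $\Theta^N=\mathrm{id}$.

For $j\in\mathbb Z/N$, let $\mathcal B_j$ consist of the germs of holomorphic families of operators with the following property: for every $\kappa$, they have type $(\Theta^j,1/\kappa,\kappa)$ for small $\delta$, locally uniformly. By Cauchy's estimate, $\bigoplus_j\mathcal B_j$ is a differential algebra. By Lemma 6(b), applying $\operatorname{Tr}$ to the $\mathcal B_1$-component gives a trace that commutes with $\partial$.

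We have a homomorphism $\rho:\mathcal T\to\mathcal B_0$, $x^\lambda\mapsto\mathbf x^\lambda$, and an element $\mathbf P=\mathbf M^{-1}\mathbf G(0,1)\in\mathcal B_1$. Since $\rho_{0,1}$ is a bimodule map,
$$\mathbf P\rho(\phi(\alpha))=\rho(\alpha)\mathbf P\qquad(\alpha\in\mathcal A).\tag{13}$$

*The operator $\mathbf P^N$ lies in $\mathcal W$.* Take $\delta$ real and small. The operator $\mathbf P^N$ is bounded and has type $(\mathrm{id},0,\kappa)$ with $\kappa$ large. By (13) it commutes with $\rho(\mathcal A)$, hence with $\rho(\mathcal T)$, and in particular with $V(i\delta c'\lambda)$ for $\lambda$ in a basis of $\Lambda$.

Each kernel entry of $V(-\zeta)\mathbf P^NV(\zeta)$ is bounded and holomorphic for $|\operatorname{Im}\zeta|<1$, and is periodic under $i\delta c'\Lambda$. By Liouville's theorem it is constant. Since $V$ is irreducible, $\mathbf P^N\in\mathcal W$.

*Its dependence on $\tau$.* The vectors $\eta(j)=\langle e,\Theta^j\xi\rangle\in\mathbb R^r$ satisfy
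$$\eta(j+1)+\eta(j-1)=I_X[\eta(j)]_+-I_Y[-\eta(j)]_+,\qquad \eta(-1)=-\langle e',\xi\rangle.$$
The matrices $I_X,I_Y$ have a common positive eigenvector, with eigenvalues $2\cos(\pi/h_X)$ and $2\cos(\pi/h_Y)$. Choose $\xi$ so that $\eta(0)=-\eta(-1)$ is this vector.

The recurrence is then solved by the sine waves $\sin((j+\frac12)\pi/h)$, alternately with $h=h_X$ and $h=h_Y$. So $\eta(j)$ is strictly positive for $h_X$ steps, then strictly negative for $h_Y$ steps, and so on periodically.

By (8), as $t\to+\infty$ the uniformly bounded operators $V(-t\Theta^{j+1}\xi)\,\mathbf P\,V(t\Theta^j\xi)$ converge strongly to
$$\mathbf M^{-1}\quad\text{if }\eta(j)<0,\qquad (\tilde q/q)^{r/24}\,\mathbf M^{-1}\prod_i\epsilon_{u^{e_i}}\,\mathbf e(-\hat e_i^2/2)\quad\text{if }\eta(j)>0.$$
For every $t$, the product of these operators over $N$ steps equals $\mathbf P^N$. The second case occurs $Nh_X/(h_X+h_Y)$ times. Hence
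$$\mathbf P^N=(\tilde q/q)^{N\sigma}z_0,$$
where $z_0\in\mathcal W$ is invertible and independent of $\delta$. This identity extends to complex $\delta$ by analyticity.

*Conclusion.* Choose a polynomial $z_1$ in $z_0$ with $z_1^N=z_0$. Let $\mathcal B$ be the centralizer of $z_1$ in $\bigoplus_j\mathcal B_j$. By (13), $\rho|_{\mathcal A}$ extends to a homomorphism $\mathfrak A\to\mathcal B$ with
$$\rho(\mathsf U^{-1})=z_1^{-1}(q/\tilde q)^\sigma\mathbf P.$$
Equip $\mathcal B$ with the trace that sends an element with $\mathcal B_1$-component $T$ to $\operatorname{Tr}(z_1T)$. It commutes with $\partial$, and its composite with $\rho$ is $Z_\gamma\pi'$. ∎

## 9. Proof of the Theorem

Write $F=F_{X,Y}$. Choose a basis $n_j=[x^{\lambda_j}E\mathsf M]$ of $\mathcal H$, with dual basis $v_j$. Let $\mathcal L_j$ be the operator attached to $v_j$ by Proposition 4.

Let $\gamma\in\Gamma(2)$ have $c>0$. Proposition 7 at $(w,\omega)=(0,1)$ gives, on an open subset of the upper half-plane,
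$$F(\gamma\tau)=q^{-\sigma}\sum_jf_1(n_j)\,g_{\gamma,j},\qquad g_{\gamma,j}=(v_j\otimes Z_\gamma)(\beta_1).$$
By Proposition 8, $\mathcal L_jg_{\gamma,j}=0$.

The operators $\mathcal L_j$ do not depend on $\gamma$. By (11), the series $f_1(n_j)$ depend on $\gamma$ only through $\chi\in\mathbb C^D$, and they depend on $\chi$ linearly.

Continue the identity to a fixed half-plane $\operatorname{Im}\tau>t_0$, along a path avoiding the singularities of the $\mathcal L_j$. For large $t_0$, every solution of $\mathcal L_j$ there is a convergent Laurent series in a fixed root of $q$. Therefore
$$\mathcal V=\operatorname{span}_{\mathbb C}\{F\circ\gamma:\gamma\in\Gamma(2)\}$$
is finite-dimensional, and $\tau\mapsto\tau+2$ acts on it with finite order. Here matrices with $c<0$ are handled by changing sign, and those with $c=0$ by the $q$-expansion of $F$.

Since $A$ is positive definite, $|F(\tau)|\le\exp\big(C(\operatorname{Im}\tau+1/\operatorname{Im}\tau)\big)$. So the elements of $\mathcal V$ grow at most exponentially at every cusp.

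Let $z$ be $1/16$ times the modular lambda function, so that $\mathbb Z[[z]]=\mathbb Z[[q^{1/2}]]$. Decompose $F$ into eigenvectors of $\tau\mapsto\tau+2$. These are finitely many series $F_\alpha\in q^\alpha\mathbb Z[[q^{1/2}]]$ with $\alpha\in\mathbb Q$, and they lie in $\mathcal V$. For suitable $k,m\ge1$, we have $z^kF_\alpha^m\in\mathbb Z[[z]]$.

This series belongs to the finite-dimensional $\Gamma(2)$-stable space spanned by $z^k$ times $m$-fold products of elements of $\mathcal V$. By the growth bound, the Wronskian differential equation of that space has coefficients in $\mathbb C(z)$. Its local monodromy is finite at $0$ and trivial outside $\{0,1/16,\infty\}$. By (R5a), each $F_\alpha$ is algebraic over $\mathbb C(z)$.

So $F$ is algebraic over $\mathbb C(z)$, and its $\Gamma(2)$-orbit is finite. Thus $F$ is a modular function for a finite-index subgroup, holomorphic on the upper half-plane and with integer Fourier coefficients. By (R5b), it is modular for a congruence subgroup. ∎

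**The remaining cases.** For two tadpoles, the identity $I_Y=[I_Y-I_X]_+$ fails, so $MS$ is not a mutation of $S$. When both diagrams have type D or E, the only missing step is the regularity of $\mathcal A^e$, which is used to obtain (6). I do not know whether it holds there.
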